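\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\ep{{\epsilon}}
\def\p{{\partial}}
\def\pb{{\bar\partial}}
\def\B{{\mathbb B}}
\def\E{{\mathcal E}}
\def\ii{{\sqrt{-1}}}
\def\n{{\mathbf n}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Solvability of Toda systems at all parameters\\ under the Jost-Lin-Wang condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(M,g)$ be a compact Riemann surface of positive genus, with area $1$ and Gaussian curvature $K$, and let $(a_{ij})$ be the Cartan matrix of any simple Lie algebra. We study the Toda system
\begin{align}\label{toda}
-\Delta u_i=\sum_{j=1}^n a_{ij}\rho_j(h_je^{u_j}-1),\qquad i=1,\dots,n,
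\end{align}
with arbitrary $\rho_i>0$. For $SU(3)$ and $\rho_1=\rho_2=4\pi$, Jost, Lin and Wang found a solution when the quantities $\Delta\log h_i+\sum_ja_{ij}\rho_j-2K$ are positive. We prove that a positive lower bound on these quantities, in the sense of distributions, gives a solution for every Lie type and at every $\rho$, critical and resonant values included. The $h_i$ may carry infinitely many conical singularities of arbitrary positive orders, or any positive singular measure. Solvability persists under all small $L^2$ perturbations of the $h_i$, in particular sign-changing ones with arbitrary nodal sets. It follows that, for measure sources which dominate a positive multiple of the area form, the Gauss-Bonnet inequalities are necessary and sufficient for solvability. The proof combines a Bochner identity for the Lax connection, an entropy estimate and a min-max scheme. It uses no classification of bubbles or of local masses.
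\end{abstract}

\section{Introduction}

Let $(M,g)$ be a compact connected Riemann surface with area $1$ and Gaussian curvature $K$. The problem of Kazdan and Warner \cite{KW} asks for which functions $h$ one can solve
\begin{align}\label{kw}
-\Delta u=\lambda(he^u-1).
\end{align}
For positive smooth $h$, compactness can be lost only when $\lambda\in8\pi\mathbb N$. At $\lambda=8\pi$, Ding-Jost-Li-Wang \cite{DJLW97} obtained a solution when $\Delta\log h+8\pi-2K>0$. Sharp estimates of bubbling solutions later showed that in positive genus the same inequality works for every $\lambda$. Let $G$ be the Green function, with $-\Delta G(\cdot,p)=\delta_p-1$ and mean value zero.

\begin{thm}[Chen-Lin \cite{CL02,CL03}, Kuo-Lin \cite{KL}]\label{thm-kl}
Let $M$ have positive genus and let $h=h^*\exp(-4\pi\sum_p\alpha_pG(\cdot,p))$, where $h^*\in C^2(M)$ is positive, the sum is finite and $\alpha_p\in\mathbb N$. If $\lambda>0$ and $\Delta\log h^*+\lambda-4\pi\sum_p\alpha_p-2K>0$ on $M$, then \eqref{kw} has a solution.
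\end{thm}

The corresponding estimates for non-integer $\alpha_p$ are in \cite{CL10}.

In this paper we consider the Toda system \eqref{toda}, which describes holomorphic curves in geometry and limits of self-dual nonabelian Chern-Simons vortices in physics. Throughout, $A=(a_{ij})$ is the Cartan matrix of a complex simple Lie algebra of rank $n\ge1$. Thus $a_{ii}=2$, $a_{ij}\le0$ for $i\ne j$, and there are $d_i>0$ such that $(d_ia_{ij})$ is symmetric and positive definite. For $n=1$ we recover \eqref{kw} with $\lambda=2\rho_1$. Write $\overline{u_i}=\int_Mu_i$ and $w=A^{-1}(u-\overline u)$. The solutions of \eqref{toda} are the critical points of
\begin{align*}
J_\rho(u)=\frac12\sum_{i,j}d_ia_{ij}\int_M\nabla w_i\cdot\nabla w_j+\sum_id_i\rho_i\overline{u_i}
\end{align*}
under the constraints $\int_Mh_ie^{u_i}=1$. For $SU(n+1)$ and positive $h_i$, Jost-Wang \cite{JW01} proved that $J_\rho$ is bounded below exactly when all $\rho_i\le4\pi$. At this threshold one has the following result.

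\begin{thm}[Li-Li \cite{LL}, Jost-Lin-Wang \cite{JLW}]\label{thm-jlw}
Let $A$ be the Cartan matrix of $SU(3)$ and let $h_1,h_2\in C^2(M)$ be positive. If $\Delta\log h_i+4\pi-2K>0$ on $M$ for $i=1,2$, then $J_{(4\pi,4\pi)}$ has a minimizer.
\end{thm}

Our starting point is the paper of Sun-Zhu \cite{SZ2}, who dropped the positivity of $h_i$ and imposed the inequality on $\{h_i>0\}$. In \cite{SZ3} they observed that this hypothesis forces $h_i\ge0$. They replaced it by the same inequality on a compact subset of $\{h_i>0\}$, which does allow a change of sign, and treated $SU(n+1)$. These works concern minimizers, so all $\rho_i\le4\pi$.

Above $4\pi$, the general existence theorems exclude a set of resonant parameters. This is so for the min-max results of Battaglia-Jevnikar-Malchiodi-Ruiz \cite{BJMR} and Battaglia \cite{Ba}, and for the recent $SU(3)$ degree formulas of Lee-Li-Wei-Yang-Zhang \cite{LLWYZ1,LLWYZ2}; see Lin-Yang-Zhong \cite{LYZ} for a priori estimates in higher rank. Resonance means $\rho_i\in4\pi\mathbb N$ for some $i$ when the $h_i$ are positive, and it is much more complicated when they have zeros of non-integer order. At resonant parameters, bubbling expansions have been obtained for certain types of $SU(3)$ blow-up (see \cite{WWZ,LLWYZ2} and their references). The number of types grows rapidly with the rank.

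We show that Theorems \ref{thm-kl} and \ref{thm-jlw} reflect one general existence principle. We say that $(\rho,h)$ satisfies the \emph{Jost-Lin-Wang condition} if $\rho\in(0,\infty)^n$, $h_i=e^{\varphi_i}$ with $\varphi_i\in L^1(M)$, and there is $c_0>0$ such that
\begin{align}\label{cond}
\nu_i:=\Delta\varphi_i+\sum_ja_{ij}\rho_j-2K\ \ge\ c_0\quad\text{as distributions},\qquad i=1,\dots,n.
\end{align}
Then $\nu_i$ is a finite positive measure, and $\varphi_i$ is locally the sum of a subharmonic and a smooth function. We always take its upper semicontinuous representative. In particular $h_i$ is bounded, but it need not be continuous and its zeros may be dense. Our main result is the following.

\begin{thm}\label{thm-main}
Let $M$ have positive genus and let $(\rho,h)$ satisfy \eqref{cond}. Then \eqref{toda} has a solution $u\in H^1(M)^n$. Moreover, there is $\delta_*>0$ such that \eqref{toda} has a solution for all data $(\tilde\rho,\tilde h)$ with
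$$|\tilde\rho_i-\rho_i|+\|\tilde h_i-h_i\|_{L^2(M)}<\delta_*,\qquad i=1,\dots,n.$$
\end{thm}

The $\tilde h_i$ may change sign, and nothing is assumed about their nodal sets. For instance, one may replace $h_i$ by $-1$ on any set of sufficiently small measure. Taking finitely many conical points, we obtain Theorem \ref{thm-kl} for all Toda systems and all real orders.

\begin{cor}\label{cor-cone}
Let $M$ have positive genus and let $h_i=h_i^*\exp(-4\pi\sum_p\alpha_{ip}G(\cdot,p))$, with $h_i^*\in C^2(M)$ positive and finitely many real numbers $\alpha_{ip}\ge0$. Then \eqref{toda} has a solution for every $\rho\in(0,\infty)^n$ such that
$$\sum_ja_{ij}\rho_j>4\pi\sum_p\alpha_{ip}+\max_M(2K-\Delta\log h_i^*),\qquad i=1,\dots,n.$$
\end{cor}

If the measures $\nu_i$ are regarded as the data, we obtain a complete criterion.

\begin{cor}\label{cor-gb}
Let $M$ have positive genus and let $\nu_1,\dots,\nu_n$ be any finite measures with $\nu_i\ge c_0\,dv_g$ for some $c_0>0$. The system
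\begin{align}\label{geom}
-\Delta U_i+2K=\sum_ja_{ij}e^{U_j}-\nu_i,\qquad i=1,\dots,n,
\end{align}
has a solution with $U_i,e^{U_i}\in L^1(M)$ if and only if
\begin{align}\label{gb}
\sum_j(A^{-1})_{ij}\big(\nu_j(M)+4\pi\chi(M)\big)>0,\qquad i=1,\dots,n.
\end{align}
In particular, on a torus it is always solvable.
\end{cor}

To our knowledge, Corollary \ref{cor-gb} is new even for $n=1$.

\begin{rem}
One cannot take $c_0=0$: on a rectangular flat torus, $-\Delta U=2e^U-8\pi\delta_0$ has no solution \cite{LW}. Nor can one allow genus zero. On the round sphere with $h=e^{-4\pi\alpha G(\cdot,p)}$, $\alpha>0$, equation \eqref{kw} has no solution for $8\pi<\lambda<8\pi(1+\alpha)$ (see \cite{BLT}), while \eqref{cond} holds for $\lambda>4\pi(2+\alpha)$. We also note that \eqref{cond} is imposed on all of $M$ and for every $i$. The criteria for minimizers in \cite{JLW,SZ3} involve only the critical indices, and in \cite{SZ3} only a part of $M$, so Theorem \ref{thm-main} does not contain them. The number $\delta_*$ is not explicit.
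\end{rem}

For general measures we have no bubbling expansions, and colliding singularities are known to produce blow-up without concentration \cite{LLTY}. We replace the usual a priori estimate by the following statement, which holds in every genus.

\begin{thm}\label{thm-comp}
Let $(\rho,h)$ satisfy \eqref{cond}. Let $\rho^k\to\rho$ with $\rho_i^k\le\rho_i$ for all $i$, and let $u^k$ solve \eqref{toda} with data $(\rho^k,h)$. If $J_{\rho^k}(u^k)\le C$, then $(u^k)$ is bounded in $H^1(M)^n$.
\end{thm}

Let us outline the proofs. If $u^k$ blows up, then $\ep_i=\exp(\overline{u_i^k}/2)\to0$ for some indices $i$, and for these indices $f_i=h_ie^{u_i^k}$ concentrates at finitely many points. The argument has three steps.
\begin{itemize}
\item In the $i$th fundamental representation, the system defines a unitary connection whose curvature is nonnegative by \eqref{cond}. A Bochner identity bounds the excess of the local mass from below by a second moment of $f_i$. Since $\rho_i^k\le\rho_i$, this moment is $O(\ep_i^2)$, so the bubbles are no wider than $\ep_i$.
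\item The energy is a sum of entropies, and its upper bound shows that the bubbles are no narrower than $\ep_i$. Rescaling by $\min_i\ep_i$ then gives an entire solution with finite second moments. The Pohozaev identity excludes it, which proves Theorem \ref{thm-comp}.
\item A min-max scheme works at the parameters $t\rho$ for almost every $t<1$ near $1$, at a level bounded above. We let $t\uparrow1$.
\end{itemize}

The connection is the classical Lax pair, whose holonomy is used in \cite{JW02,JLW}. The identity we apply to it is a linear form of the Chern-Weil formula for subbundles, with parabolic weights as in \cite{Si}. The min-max scheme follows \cite{DJLW99,BDM,BJMR}, with Struwe's monotonicity trick \cite{St}; the idea of placing different components on disjoint curves is from \cite{BJMR}. We detect the linking by moments, in the spirit of \cite{CH}, and use the duality with logarithmic energies as in \cite{SW}.

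The paper is organized as follows. Sect. 2 contains the first properties of a blowing-up sequence. In Sect. 3 we prove the lower bound for the local mass, and in Sect. 4 we deduce Theorem \ref{thm-comp}. Theorem \ref{thm-main} and its corollaries are proved in Sect. 5. The letters $C$ and $c$ denote positive constants which may change from one occurrence to the next, and we pass to subsequences without relabeling. Geodesic balls are denoted by $B_r(x)$, and $\B_r=\{z\in\mathbb C:|z|<r\}$, $\B=\B_1$, $\B^*=\B\setminus\{0\}$.

\section{Analysis on a sequence of solutions}

We shall use two standard facts.
\begin{itemize}
\item[(F1)] (\cite[Theorem 1]{BM}) If $-\Delta v=F$ in $\B$, $v=0$ on $\p\B$ and $q\|F\|_{L^1}\le2\pi$, then $\int_\B e^{q|v|}\le C$ with an absolute constant.
\item[(F2)] (\cite[Theorem 4.1.9]{Ho}) Let $v_k$ be subharmonic on a domain and locally uniformly bounded above. Then either $v_k\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic $v$, and then $\limsup_k\sup_Ev_k\le\sup_Ev$ for compact $E$. Adding $C|z|^2$, the same holds when $\Delta v_k\ge-C$ in place of $\Delta v_k\ge0$.
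\end{itemize}

\begin{lem}\label{lem-eps}
If $U$ is upper semicontinuous and bounded above, $-\Delta U\le2e^U$ in $\B_r$ and $\int_{\B_r}e^U\le1$, then $\sup_{\B_{r/2}}e^U\le Cr^{-2}\int_{\B_r}e^U$.
\end{lem}
\begin{proof}
We may take $r=1$. Let $-\Delta v=2e^U$ in $\B$ with $v=0$ on $\p\B$. Then $v\ge0$, and $\int_\B e^{2v}\le C$ by (F1). Since $U-v$ is subharmonic, $e^{U-v}\le C\int_\B e^U$ on $\B_{3/4}$. Hence $e^U$ is bounded in $L^2(\B_{3/4})$, and Green's formula gives $v\le C$ on $\B_{1/2}$.
\end{proof}

In this section and in Sect. 4, $u^k$ is as in Theorem \ref{thm-comp}, and we suppose for contradiction that $\|u^k\|_{H^1}\to\infty$. We mostly omit the index $k$. Since the $h_i$ are bounded, $u\in W^{2,q}$ for all $q<\infty$. Put
$$f_i=h_ie^{u_i},\qquad\ep_i=e^{\overline{u_i}/2}.$$
Integrating \eqref{toda} gives $\int_Mf_i=1$. By Jensen's inequality $\overline{u_i}\le-\int_M\varphi_i$, so $\ep_i\le C$. We may assume that each $\ep_i$ converges, and we set
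$$I=\{i:\ep_i\to0\}.$$
This set is not empty. Otherwise the means would be bounded, and $J_{\rho^k}(u)\le C$ would bound the gradients. Since $-\Delta w_i=\rho_i^k(f_i-1)$, the quadratic part of $J_{\rho^k}$ equals $\frac12\sum_id_i\rho_i^k\int_M(f_i-1)u_i$. Therefore
\begin{align}\label{entropy}
J_{\rho^k}(u)=\frac12\sum_id_i\rho_i^k\left(\int_Mf_i\log(\ep_i^2f_i)-\int_Mf_i\varphi_i\right).
\end{align}

In an isothermal chart, where $g=e^\omega|dz|^2$, the functions $U_j=\log(\rho_j^kf_j)+\omega$ satisfy
\begin{align}\label{local}
-\Delta U_j=\sum_la_{jl}e^{U_l}-\nu_j^k,\qquad\nu_j^k=\nu_j+\sum_la_{jl}(\rho_l^k-\rho_l)\,dv_g,
\end{align}
with the Euclidean Laplacian. For large $k$ we have $\nu_j^k\ge\frac{c_0}2dv_g$, so $-\Delta U_j\le2e^{U_j}$. By Lemma \ref{lem-eps} there are $\eta_0,r_0\in(0,1)$ such that
\begin{align}\label{epsreg}
r\le r_0,\quad f_j(x)>r^{-2}\quad\Longrightarrow\quad\int_{B_r(x)}f_j\ge\eta_0.
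\end{align}
Let $f_i\,dv_g\rightharpoonup\mu_i$, and let $S_i$ be the finite set $\{p:\mu_i(\{p\})\ge\eta_0\}$.

\begin{lem}\label{lem-out}
On each compact subset of $M\setminus S_i$ we have $f_i\le C\ep_i^2$. In particular, $\mu_i$ is supported on $S_i$ for $i\in I$.
\end{lem}
\begin{proof}
By \eqref{epsreg}, $f_i$ is locally uniformly bounded on $M\setminus S_i$. Since $G\ge-C$ and $a_{ij}\le0$ for $j\ne i$,
$$u_i-\overline{u_i}=\sum_ja_{ij}\rho_j^k\,G*f_j\le2\rho_i^k\,G*f_i+C.$$
The right side is locally uniformly bounded on $M\setminus S_i$, and $h_i\le C$.
\end{proof}

The distance to the bubbles of $f_i$ will be measured by
$$\phi_i(x)=\min\Big\{1,\ \inf_{y\in M}\big(f_i(y)^{-1/2}+d(x,y)\big)\Big\}.$$
This function is $1$-Lipschitz and satisfies $\phi_i^2f_i\le1$.

\begin{lem}\label{lem-area}
The set $\{\phi_i<t\}$ has area at most $Ct^2$ for all $t>0$.
\end{lem}
\begin{proof}
We may assume $t\le r_0$. Each point of this set is within distance $t$ of $\{f_i>t^{-2}\}$. By \eqref{epsreg}, a maximal $2t$-separated subset of $\{f_i>t^{-2}\}$ has at most $1/\eta_0$ points. The balls of radius $3t$ about them cover $\{\phi_i<t\}$.
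\end{proof}

\section{The lower bound for the local mass}

This section is local, and all norms and integrals are Euclidean. In the next proposition no bound is required on the components $U_j$ with $j\ne i$.

\begin{prop}\label{prop-key}
Fix an index $i$ and numbers $\alpha_1,\dots,\alpha_n\ge0$ and $\sigma\in\mathbb R$. There is $\eta>0$, and for each $c_1>0$ there are $r\in(0,1/2)$ and $C$, with the following property. Suppose that in a neighborhood of $\overline\B$ the functions $e^{U_j}$ are bounded and
$$-\Delta U_j=\sum_la_{jl}e^{U_l}-4\pi\alpha_j\delta_0-\nu_j',\qquad j=1,\dots,n,$$
where the $\nu_j'$ are measures with $\nu_j'\ge c_1dx$ and $\nu_j'(\overline\B)<\eta$. Put
$$\delta=\int_\B e^{U_i}-\sigma,\qquad\theta=\sup_{r/2\le|z|\le1}e^{U_i}.$$
Then for every $1$-Lipschitz $\phi\ge0$ with $\phi=0$ on $\p\B$ and $\phi^2e^{U_i}\le1$,
\begin{align}\label{key}
\delta\ \ge\ \frac1C\int_\B\phi^2e^{U_i}-C(\delta^2+\theta+\theta^2).
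\end{align}
\end{prop}

Until the last paragraph of this section we assume in addition that $U_j-2\alpha_j\log|z|$ is $C^2$ near $\overline\B$. Then $\nu_j'$ is a continuous function.

Let $E_j,F_j,H_j$ be Chevalley generators of the simple Lie algebra with $[E_j,F_l]=\delta_{jl}H_j$ and $[H_j,F_l]=-a_{lj}F_l$. Let $V$ be its $i$th fundamental representation, with a Hermitian product for which $F_j=E_j^*$. Let $e_0$ be a unit highest weight vector, so that $E_je_0=0$ and $H_je_0=\delta_{ij}e_0$. The space $V$ is the orthogonal sum of finitely many weight spaces $V_\n$, $\n=(n_1,\dots,n_n)$. Here $V_\n$ is spanned by the vectors obtained from $e_0$ by applying each $F_j$ exactly $n_j$ times, in any order. Let $N_j$ act on $V_\n$ as multiplication by $n_j$. Then
\begin{align}\label{alg}
[N_l,F_j]=\delta_{lj}F_j,\qquad[N_l,E_j]=-\delta_{lj}E_j,\qquad H_j=\delta_{ij}-\sum_la_{lj}N_l.
\end{align}
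We have $F_je_0=0$ for $j\ne i$, and $e_1=F_ie_0$ is a unit vector. Hence $N_i\ge1$ on $e_0^\perp$.

Define
\begin{gather*}
y(z)=\frac1{2\pi}\int_\B\log|z-\zeta|\,e^{U_i(\zeta)}d\zeta-\frac\sigma{2\pi}\log|z|,\qquad b_j=\frac12e^{U_j/2},\\
\Lambda=y+\sum_jU_jN_j,\qquad\Theta=\sum_j\nu_j'N_j\ge0.
\end{gather*}
On $V$-valued functions on $\B^*$ consider the operators
$$D'=\p+\tfrac12\p\Lambda-\sum_jb_jF_j,\qquad D''=\pb-\tfrac12\pb\Lambda+\sum_jb_jE_j,$$
where $\p=\p/\p z$. They form a unitary connection, that is, $\p\langle\tau,\tau'\rangle=\langle D'\tau,\tau'\rangle+\langle\tau,D''\tau'\rangle$. With $|D\tau|^2=|D'\tau|^2+|D''\tau|^2$, Kato's inequality reads $|\nabla|\tau||^2\le2|D\tau|^2$.

\begin{lem}\label{lem-boch}
On $\B^*$ we have $[D',D'']=-\frac14\Theta$. If $\tau$ is smooth on $\overline\B$ and vanishes near $0$, then
\begin{align}\label{boch}
\int_\B\Big(|D'\tau|^2+\frac14\langle\Theta\tau,\tau\rangle-|D''\tau|^2\Big)=\frac12\int_{\p\B}\langle(zD'-\bar zD'')\tau,\tau\rangle\,ds.
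\end{align}
\end{lem}
\begin{proof}
By \eqref{alg}, the coefficients of $E_j$ and $F_j$ in $[D',D'']$ are $\p b_j-\frac12b_j\p U_j=0$ and its conjugate. What remains is $\frac14(\sum_je^{U_j}H_j-\Delta\Lambda)$. On $\B^*$,
$$\Delta\Lambda=e^{U_i}+\sum_l\Big(\nu_l'-\sum_ja_{lj}e^{U_j}\Big)N_l=\Theta+\sum_je^{U_j}H_j.$$
This proves the first assertion. The integrand on the left of \eqref{boch} is therefore $\pb\langle D'\tau,\tau\rangle-\p\langle D''\tau,\tau\rangle$, and Stokes' theorem applies.
\end{proof}

The next lemma says that solutions of $D'\psi=0$ cannot concentrate, however the $U_j$ behave.

\begin{lem}\label{lem-noconc}
There are $\eta>0$ and $s\in(0,1/2)$, depending only on $A,i,\alpha,\sigma$, with the following property. If $\nu_j'(\overline\B)<\eta$ for all $j$, then every weak solution $\psi\in L^2(\B;V)$ of $D'\psi=0$ in $\B^*$ satisfies $\int_{\B_s}|\psi|^2\le\frac12\int_\B|\psi|^2$.
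\end{lem}
\begin{proof}
On $V_\n$ we have $\Lambda=2c_\n\log|z|+O(1)$, where $c_\n=\sum_j\alpha_jn_j-\sigma/4\pi$. Choose $\kappa\in(0,1)$ so that none of the finitely many sets $\mathbb Z-c_\n$ meets $(0,\kappa)$. The equation for the component $\psi_\n$ is
\begin{align}\label{tri}
\p(e^{\Lambda/2}\psi_\n)=e^{\Lambda/2}\sum_jb_j(F_j\psi)_\n.
\end{align}
Its right side involves only components with a smaller value of $\sum_jn_j$. In particular $\psi\in C^2(\B^*)$.

We first claim that $|\psi|=O(|z|^{\kappa-1})$ near $0$, with a constant which may depend on $U$ and $\psi$. We use induction on $\sum_jn_j$. Choose $l\in\mathbb Z$ with $c'=c_\n+l\in(-1,0]$, and put $\xi=\bar z^le^{\Lambda/2}\psi_\n$. Then $|\psi_\n|$ is comparable to $|z|^{-c'}|\xi|$. Since the $b_j$ are bounded, \eqref{tri} and the induction hypothesis give $\p\xi=O(|z|^{c'+\kappa-1})$. The exponent lies in $(-2,0)$, so the Cauchy transform gives $\xi_1=O(|z|^{c'+\kappa-1})$ with $\p\xi_1=\p\xi$ near $0$. Now $\xi-\xi_1$ is antiholomorphic in a punctured disc, and $|z|^{-c'}(\xi-\xi_1)\in L^2$. Its Laurent series therefore contains only powers $\bar z^m$ with $m+1-c'>0$. For these $m+1-c'\ge\kappa$, and the claim follows.

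By Lemma \ref{lem-boch}, $\pb|\psi|^2=\langle D''\psi,\psi\rangle$ and $\p\pb|\psi|^2=|D''\psi|^2-\frac14\langle\Theta\psi,\psi\rangle$. Thus $\Delta\log|\psi|^2\ge-{\rm tr}\,\Theta$ where $\psi\ne0$. Let $\Psi\le0$ solve $\Delta\Psi={\rm tr}\,\Theta$ in $\B$ with zero boundary values. Unless $\psi\equiv0$, the function
$$\log|\psi|^2+2(1-\kappa)\log|z|+\Psi$$
is subharmonic in $\B^*$. By the claim it is bounded above near $0$, so it is subharmonic in $\B$. Its exponential is at most $|\psi|^2$, and the mean value inequality gives
$$|\psi|^2\le\frac4\pi\|\psi\|_{L^2(\B)}^2\,|z|^{2\kappa-2}e^{-\Psi}\quad\text{in }\B_{1/2}.$$
Take $\eta=\pi\kappa/\sum_j{\rm tr}\,N_j$. Then $\|e^{-\Psi}\|_{L^{2/\kappa}}\le C$ by (F1). H\"older's inequality yields $\int_{\B_s}|\psi|^2\le C_\kappa s^\kappa\int_\B|\psi|^2$, and we take $s$ small.
\end{proof}

We now construct a section of small energy, where the energy is
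$$\E(\tau)=\int_\B\Big(|D\tau|^2+\frac14\langle\Theta\tau,\tau\rangle\Big).$$
Since $\int_0dt/(t|\log t|)$ diverges, there are $r\in(0,s)$ and a radial Lipschitz function $0\le\chi\le1$ such that
\begin{align}\label{chi}
\chi=0\text{ on }\B_r,\qquad\chi=1\text{ outside }\B_s,\qquad|\nabla\chi|\le\frac1{8|z||\log|z||}.
\end{align}
This fixes $r$. Put $\Omega=\{r<|z|<1\}$. The function
$$Y(z)=\frac1{2\pi}\int_{\B_{r/2}}\log(1-\zeta/z)\,e^{U_i(\zeta)}d\zeta$$
is holomorphic for $|z|>r/2$. There $y-{\rm Re}\,Y$ is the sum of $\frac1{2\pi}(\delta+O(\theta))\log|z|$ and the Newton potential of a density bounded by $\theta$. Let $\tau_*=e^{-\ii\,{\rm Im}Y/2}e_0$. Up to the same phase factor,
$$D'\tau_*=\tfrac12\p(y-{\rm Re}\,Y)e_0-b_ie_1,\qquad D''\tau_*=-\tfrac12\pb(y-{\rm Re}\,Y)e_0.$$
Consequently
\begin{align}\label{model}
\int_\Omega|D\tau_*|^2\le C(\delta^2+\theta+\theta^2).
\end{align}
Since ${\rm Im}\,Y$ is single-valued, the right side of \eqref{boch} for $\tau_*$ equals $\frac14\int_{\p\B}\p y/\p|z|\,ds=\delta/4$.

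By \eqref{boch}, $\E(v)=2\|D''v\|_{L^2}^2$ for $v\in C_c^\infty(\B^*;V)$. Let $\mathcal H$ be the completion of this space in the norm $\|D''v\|_{L^2}$. By the inequalities of Kato and Poincar\'e, its elements are $L^2$ functions, of class $H^1$ away from $0$, with $|v|\in H_0^1(\B)$. It contains every element of $H_0^1(\B;V)$ which vanishes near $0$. Fix a smooth $\tau_{**}$ which equals $\tau_*$ near $\p\B$ and vanishes near $0$. Let $\tau$ minimize $\|D''\tau\|_{L^2}$ on $\tau_{**}+\mathcal H$.

\begin{lem}\label{lem-energy}
We have $\delta\ge2\E(\tau)-C(\delta^2+\theta+\theta^2)$.
\end{lem}
\begin{proof}
Put $\psi=D''\tau$. By \eqref{boch} and density,
\begin{align}\label{cw}
\delta/4=\E(\tau)-2\|\psi\|_{L^2}^2.
\end{align}
By minimality $\psi$ is orthogonal to $D''\mathcal H$. Hence $D'\psi=0$ in $\B^*$, and Lemma \ref{lem-noconc} gives $\|\psi\|_{L^2}^2\le2\int\chi|\psi|^2$. Testing the orthogonality with $\chi(\tau-\tau_*)\in\mathcal H$, we get
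$$\int\chi|\psi|^2=\int_\Omega\big\langle\psi,\ \chi D''\tau_*-\pb\chi\,(\tau-\tau_*)\big\rangle.$$
The function $q=|\tau-\tau_*|$ vanishes on $\p\B$. Hardy's inequality in the variable $-\log|z|$ gives $\int_\Omega q^2(|z|\log|z|)^{-2}\le4\int_\Omega|\nabla q|^2$. Together with \eqref{chi}, $|\pb\chi|=\frac12|\nabla\chi|$ and Kato's inequality, this yields
$$\|q\,\pb\chi\|_{L^2}\le\frac18\|\nabla q\|_{L^2(\Omega)}\le\frac{\sqrt2}8\big(\E(\tau)^{1/2}+\|D\tau_*\|_{L^2(\Omega)}\big).$$
Therefore $\|\psi\|_{L^2}\le\frac{\sqrt2}4\E(\tau)^{1/2}+3\|D\tau_*\|_{L^2(\Omega)}$, and so
$$\|\psi\|_{L^2}^2\le\frac14\E(\tau)+18\int_\Omega|D\tau_*|^2.$$
We conclude by \eqref{model} and \eqref{cw}.
\end{proof}

\begin{lem}\label{lem-cacc}
For $\phi$ as in Proposition \ref{prop-key}, $\int_\B\phi^2e^{U_i}\le C\E(\tau)$.
\end{lem}
\begin{proof}
Write $\tau=\tau_0e_0+\tau^\perp$ with $\tau^\perp\perp e_0$, and put $\tau_1=\langle\tau,e_1\rangle$. Then
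\begin{align*}
P&:=\langle D'\tau,e_1\rangle=\p\tau_1+\tfrac12\p(U_i+y)\tau_1-b_i\tau_0,\\
Q&:=\langle D''\tau,e_0\rangle=\pb\tau_0-\tfrac12\pb y\,\tau_0+b_i\tau_1.
\end{align*}
Since $\p b_i=\frac12b_i\p U_i$, it follows that
$$\p(b_i\tau_1\overline{\tau_0})=b_i^2(|\tau_0|^2-|\tau_1|^2)+b_i(P\overline{\tau_0}+\tau_1\overline Q).$$
We multiply by $\phi^2$ and integrate by parts. Using $\phi\le1$, $\phi b_i\le1$, $|\nabla\phi|\le1$ and Cauchy's inequality, we obtain
$$\int_\B\phi^2b_i^2|\tau|^2\le C\int_\B\big(|D\tau|^2+|\tau^\perp|^2\big).$$
This computation is valid for smooth sections vanishing near $0$, and the inequality extends to $\tau$ by density. As $N_i\ge1$ on $e_0^\perp$, we have $\langle\Theta\tau,\tau\rangle\ge c_1|\tau^\perp|^2$. So the right side is at most $C\E(\tau)$. Finally $|\tau|-1\in H_0^1(\B)$, whence
$$\int_\B\phi^2e^{U_i}\le2\int_\B\phi^2e^{U_i}|\tau|^2+2\int_\B(|\tau|-1)^2\le C\E(\tau)$$
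by the inequalities of Poincar\'e and Kato.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
Under the extra regularity assumption, \eqref{key} follows from Lemmas \ref{lem-energy} and \ref{lem-cacc}. In general, choose $R>1$ so that the hypotheses hold near $\overline{\B_R}$. There we write $U_j=2\alpha_j\log|z|+q_j+y_j$, with $\Delta q_j=\nu_j'$ and $y_j\in C^1$. Let $q_j^t\downarrow q_j$ be the radial mollifications of $q_j$, and put $e_l^t=|z|^{2\alpha_l}e^{q_l^t+y_l}$. These H\"older continuous functions decrease to $e^{U_l}$. Adding to $y_j$ a Newton potential over $\B_R$, we find $y_j^t\in C^2(\B_R)$ with $-\Delta y_j^t=\sum_la_{jl}e_l^t$ and $y_j^t\to y_j$ uniformly. Then $U_j^t=2\alpha_j\log|z|+q_j^t+y_j^t$ solves the system with $\nu_j'$ replaced by
$$\Delta q_j^t+\sum_la_{jl}e_l^t\big(e^{y_l^t-y_l}-1\big).$$
For small $t$ this function is at least $c_1/2$, and its integral over $\B$ is less than $\eta$. By Dini's argument for decreasing continuous functions, $(\phi/2)^2e^{U_i^t}\le1$ for small $t$, and the numbers $\theta^t$ associated with $U^t$ satisfy $\limsup\theta^t\le\theta$. We apply the regular case to $U^t$ and $\phi/2$, and let $t\to0$.
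\end{proof}

\section{Proof of Theorem \ref{thm-comp}}

We return to the sequence of Sect. 2. The assumption $\rho_i^k\le\rho_i$ is used only in the next lemma.

\begin{lem}\label{lem-moment}
For $i\in I$ we have $\int_M\phi_i^2f_i\le C\ep_i^2$.
\end{lem}
\begin{proof}
For $p\in S_i$ put $\sigma_p=\rho_i\mu_i(\{p\})$ and $4\pi\alpha_j=\nu_j(\{p\})$. Let $\eta$ be given by Proposition \ref{prop-key} for these numbers. Choose disjoint isothermal discs $D_p\cong\B$ centered at the points $p$, so small that $\nu_j(\overline{D_p}\setminus\{p\})<\eta$ for all $j$ and $\overline{D_p}\cap S_i=\{p\}$. By \eqref{local}, the proposition applies on $D_p$ for large $k$, with constants independent of $k$. By Lemma \ref{lem-out}, $\theta\le C\ep_i^2$ and $\sum_p\sigma_p=\rho_i$. Moreover, the numbers $\delta(p)=\rho_i^k\int_{D_p}f_i-\sigma_p$ tend to $0$.

Taking $\phi=0$ in \eqref{key} and absorbing $\delta(p)^2$, we find $\delta(p)\ge-C\ep_i^2$. On the other hand,
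$$\sum_{p\in S_i}\delta(p)\le\rho_i^k-\rho_i\le0.$$
Hence $|\delta(p)|\le C\ep_i^2$ for every $p$. Now \eqref{key} with $\phi=c(1-|z|)\phi_i$, for a small fixed $c$, gives the required bound on the part $\{|z|<1/2\}$ of each $D_p$. On the rest of $M$ it follows from Lemma \ref{lem-out}.
\end{proof}

\begin{lem}\label{lem-ent}
For every $i$ we have $\int_Mf_i\log^+(\ep_i^2f_i)+\int_Mf_i|\varphi_i|\le C$.
\end{lem}
\begin{proof}
By \eqref{entropy}, $J_{\rho^k}(u)\le C$ and $\varphi_i\le C$, it suffices to show that $\int_Mf_i\log^-(\ep_i^2f_i)\le C$ for all $i$. For $i\notin I$ the integrand is at most $\ep_i^{-2}\le C$. For $i\in I$ put $\omega_i=\ep_i^{-2}(1+\phi_i/\ep_i)^{-3}$. By Lemma \ref{lem-area},
$$\int_M\omega_i\le C\int_0^\infty\ep_i^{-3}(1+t/\ep_i)^{-4}t^2dt\le C.$$
Furthermore,
$$f_i\log^-(\ep_i^2f_i)\le f_i\log^+\frac{\omega_i}{f_i}+3f_i\log\Big(1+\frac{\phi_i}{\ep_i}\Big)\le\omega_i+\frac{3f_i\phi_i}{\ep_i}.$$
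The last term has bounded integral by Lemma \ref{lem-moment} and the Cauchy-Schwarz inequality.
\end{proof}

The following consequence of the Pohozaev identity will provide the contradiction.

\begin{lem}\label{lem-liou}
Let $I'\subset\{1,\dots,n\}$ be nonempty. The system $-\Delta v_j=\sum_{l\in I'}a_{jl}e^{v_l}$, $j\in I'$, has no smooth solution on $\mathbb C$ such that every $v_j$ is bounded above and $\int(1+|z|^2)e^{v_j}<\infty$.
\end{lem}
\begin{proof}
Suppose $v$ is such a solution. Put $s_j=\int e^{v_j}>0$ and $s_j'=\sum_{l\in I'}a_{jl}s_l$. The hypotheses imply $\int\log|z-\zeta|\,e^{v_l(\zeta)}d\zeta=s_l\log|z|+O(1)$ as $z\to\infty$. An entire harmonic function bounded above by $C\log(2+|z|)$ is constant. Therefore
$$v_j(z)=C_j-\frac1{2\pi}\sum_{l\in I'}a_{jl}\int\log|z-\zeta|\,e^{v_l(\zeta)}d\zeta=-\frac{s_j'}{2\pi}\log|z|+O(1).$$
Since the second moments are finite, $s_j'>8\pi$ for all $j\in I'$. On the other hand, integrating by parts and symmetrizing in $(z,j)$ and $(\zeta,l)$, we get
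\begin{align*}
2\sum_jd_js_j&=-\sum_jd_j\int e^{v_j}\,z\cdot\nabla v_j\\
&=\frac1{2\pi}\sum_{j,l}d_ja_{jl}\iint\frac{z\cdot(z-\zeta)}{|z-\zeta|^2}e^{v_j(z)}e^{v_l(\zeta)}=\frac1{4\pi}\sum_jd_js_js_j'.
\end{align*}
Thus $\sum_jd_js_j(s_j'-8\pi)=0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-comp}]
We may assume that $\ep:=\min_j\ep_j=\ep_{i_0}$ for a fixed $i_0\in I$. By Lemma \ref{lem-moment}, $\min_M\phi_{i_0}\le C\ep$. So there are points $x_k$ with $f_{i_0}(x_k)>(C\ep)^{-2}$, and \eqref{epsreg} gives
\begin{align}\label{nontriv}
\int_{B_{C\ep}(x_k)}f_{i_0}\ge\eta_0.
\end{align}
Take an isothermal chart about $\lim x_k$, let $z_k$ be the coordinate of $x_k$, and put
$$v_j^k(z)=U_j(z_k+\ep z)+2\log\ep,\qquad\varphi_j^k(z)=\varphi_j(z_k+\ep z).$$
Lemma \ref{lem-ent} gives, on the rescaled chart,
\begin{align}\label{resc}
\int e^{v_j^k}\Big(1+\log^+\big(\ep_j^2\ep^{-2}e^{v_j^k}\big)+|\varphi_j^k|\Big)\le C.
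\end{align}
Since $\ep_j\ge\ep$, the functions $e^{v_j^k}$ are uniformly integrable. By Lemma \ref{lem-eps}, there is a single constant $C$ such that $v_j^k\le C$, and hence $\Delta v_j^k\ge-C$, on each compact set for large $k$. By (F2), each $v_j^k$ either tends to $-\infty$ locally uniformly, or converges in $L^1_{\rm loc}$ and almost everywhere to a function $v_j\le C$. Let $I'$ be the set of indices of the second kind. By \eqref{nontriv}, $i_0\in I'$.

Let $j\in I'$. By \eqref{resc} and Fatou's lemma, $\ep_j\le C\ep$; in particular $j\in I$. For the same reason, no subsequence of $\varphi_j^k$ tends to $-\infty$ locally uniformly. As $\varphi_j^k\le C$ and $\Delta\varphi_j^k\ge-C\ep^2$, it follows from (F2) that $\varphi_j^k$ converges in $L^1_{\rm loc}$ to a subharmonic function on $\mathbb C$ which is bounded above. Such a function is constant. So the rescalings of the measures $\nu_j^k$, which equal $\Delta\varphi_j^k+O(\ep^2)$, tend to zero. Passing to the limit in \eqref{local}, we obtain
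$$-\Delta v_j=\sum_{l\in I'}a_{jl}e^{v_l}\quad\text{on }\mathbb C,\qquad\int e^{v_j}<\infty,\qquad j\in I'.$$
The $v_j$ are smooth by elliptic regularity.

By Lemma \ref{lem-eps}, $e^{v_j}=o(|z|^{-2})$ at infinity. Hence, by (F2), there is $R$ with the following property: for each fixed $z$ with $|z|>R$ and all large $k$, we have $e^{v_j^k}\le|z|^{-2}$ on the disc of radius $|z|/2$ about $z$. By the definition of $\phi_j$, this implies $\phi_j(z_k+\ep z)\ge c\ep|z|$. Lemma \ref{lem-moment} and Fatou's lemma now give
$$\int_{|z|>R}|z|^2e^{v_j}\le C\liminf_{k\to\infty}\ep^{-2}\int_M\phi_j^2f_j\le C,\qquad j\in I'.$$
This contradicts Lemma \ref{lem-liou}.
\end{proof}

\section{Completion of the proof of Theorem \ref{thm-main}}

Let $X=H^1(M)^n/\mathbb R^n$, with the Hilbert norm $\|w\|^2=\sum_{i,j}d_ia_{ij}\int_M\nabla w_i\cdot\nabla w_j$. In this section, for $w\in X$ we write $u=Aw$ and $f_i=h_ie^{u_i}/\int_Mh_ie^{u_i}$. For $t\in(0,1]$ put
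$$\Phi(w)=\sum_id_i\rho_i\log\int_Mh_ie^{u_i-\overline{u_i}},\qquad I_t(w)=\frac1{2t}\|w\|^2-\Phi(w).$$
By the inequalities of Moser-Trudinger and Jensen, on bounded subsets of $X$ the functions $e^{u_i-\overline{u_i}}$ are bounded in every $L^q$, $q<\infty$, and the integrals in $\Phi$ are bounded away from zero. So $\Phi$ is $C^1$ and $\nabla\Phi$ is compact. A critical point of $I_t$ satisfies $-\Delta w_i=t\rho_i(f_i-1)$. After normalization it gives a solution of \eqref{toda} with data $(t\rho,h)$ and energy $J_{t\rho}=tI_t(w)$.

Define integers $m_i\ge0$ by $4\pi m_i<\rho_i\le4\pi(m_i+1)$, and fix $t_*\in(0,1)$ with $t_*\rho_i>4\pi m_i$ for all $i$. Since the genus is positive, $M$ contains a nonseparating annulus. Its projection onto the unit circle $S^1$ extends to a continuous map $\Pi:M\to S^1$. In this annulus we choose disjoint parallel loops $\gamma_1,\dots,\gamma_n:S^1\to M$ with $\Pi\circ\gamma_i={\rm id}$, which avoid the countably many atoms of the $\nu_j$. Define the continuous map
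$$\mathcal M=(\mathcal M_1,\dots,\mathcal M_n),\qquad\mathcal M_i(w)=\Big(\int_M\Pi^lf_i\Big)_{l=1}^{m_i}\in\mathbb C^{m_i},$$
and let $Z=\mathcal M^{-1}(0)$.

\begin{lem}\label{lem-low}
For each $t<1$, $I_t$ is bounded below on $Z$.
\end{lem}
\begin{proof}
Take $w\in Z$ with mean zero, and put $v_i=\rho_iG*f_i$. We have
$$\log\int_Mh_ie^{u_i}=\int_Mf_iu_i-\int_Mf_i\log\frac{f_i}{h_i}\le\int_Mf_iu_i-\int_Mf_i\log^+f_i+C.$$
Also $\sum_id_i\rho_i\int_Mf_iu_i=\langle v,w\rangle_X\le\frac1{2t}\|w\|^2+\frac t2\|v\|^2$. The off-diagonal terms of $\|v\|^2$ are bounded above, because $a_{ij}\le0$ and $G\ge-C$. Hence
\begin{align}\label{dual}
I_t(w)\ge\sum_id_i\rho_i\Big(\int_Mf_i\log^+f_i-t\rho_i\int_Mf_i\,G*f_i\Big)-C.
\end{align}

Fix $\varepsilon\in(0,1)$. For $x\in M$ let $P_x=|\sum_{l=0}^{m_i}(\Pi\,\overline{\Pi(x)})^l|^2$. Since $w\in Z$, we have $\int_MP_xf_i=m_i+1$, whereas $P_x(x)=(m_i+1)^2$. By uniform continuity there is $r\in(0,1)$, independent of $x$ and $w$, such that
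$$\int_{B_r(x)}f_i\le\frac{1+\varepsilon}{m_i+1}.$$
Young's inequality $ab\le a\log^+a+e^b$ gives, for $d(x,y)<r$,
$$(2-\varepsilon)f_i(y)\log\frac1{d(x,y)}\le f_i(y)\log^+f_i(y)+d(x,y)^{\varepsilon-2}.$$
We multiply by $f_i(x)$ and integrate over $\{d(x,y)<r\}$. As $G=\frac1{2\pi}\log\frac1d+O(1)$, this yields
$$\int_Mf_i\,G*f_i\le\frac{1+\varepsilon}{2\pi(2-\varepsilon)(m_i+1)}\int_Mf_i\log^+f_i+C_\varepsilon.$$
Since $t\rho_i<4\pi(m_i+1)$, the lemma follows from \eqref{dual} for small $\varepsilon$.
\end{proof}

Next we construct test functions. For $m\ge1$, let $\mathcal C_m\subset\mathbb C^m$ be the set of moment vectors $(\int z^ld\zeta)_{l=1}^m$ of probability measures $\zeta$ on $S^1$. It is compact and convex, with $0$ in its interior. We recall Carath\'eodory's description of its boundary. A supporting hyperplane at $y\in\p\mathcal C_m$ gives a nonzero nonnegative trigonometric polynomial of degree at most $m$, which vanishes on the support of every measure representing $y$. Such a polynomial has at most $m$ zeros. By the Vandermonde determinant, $y$ is therefore represented by a unique measure $\zeta_y$, which has at most $m$ atoms. By uniqueness, $\zeta_y$ depends weakly continuously on $y$.

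Let $\mathcal C=\prod_{m_i\ge1}\mathcal C_{m_i}$. If all $m_i=0$, then $\mathcal C$ is a point, $\p\mathcal C=\emptyset$ and $Z=X$. Fix $r_1>0$, less than the injectivity radius, such that the $r_1$-neighborhoods of the loops $\gamma_i$ are disjoint. Put $\beta_\lambda(d)=\min\{1,\max\{1/\lambda,d/r_1\}\}$. For $T>1$ we define $W^T:\mathcal C\to X$ as follows. If $m_i=0$, put $W_i=0$ and $\lambda_i=1$. Otherwise write $y_i=s_iy_i'$ with $s_i\in[0,1]$ and $y_i'\in\p\mathcal C_{m_i}$, and put
$$\lambda_i=T^{s_i},\qquad W_i(x)=\frac12\log\int_{S^1}\beta_{\lambda_i}\big(d(x,\gamma_i(z))\big)^{-4}d\zeta_{y_i'}(z).$$
Since $W_i=0$ when $s_i=0$, the map $W^T$ is well defined and continuous.

\begin{lem}\label{lem-test}
There are $L$ and $c>0$, independent of $T$, such that for $t\in[t_*,1]$,
$$I_t\circ W^T\le L\ \text{ on }\mathcal C,\qquad I_t\circ W^T\le L-c\log T\ \text{ on }\p\mathcal C.$$
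For large $T$, every continuous map $\mathcal C\to X$ which equals $W^T$ on $\p\mathcal C$ takes a value in $Z$.
\end{lem}
\begin{proof}
Let $z_l$ be the atoms of $\zeta_{y_i'}$ and put $x_l=\gamma_i(z_l)$. The $W_i$ are nonnegative, and have disjoint supports and bounded means. Since $|\nabla W_i|\le2\max_l|\nabla\log\beta_{\lambda_i}(d(\cdot,x_l))|$, we have $\int_M|\nabla W_i|^2\le8\pi m_i\log\lambda_i+C$. Thus
\begin{align}\label{test1}
\frac12\|W\|^2\le\sum_i8\pi d_im_i\log\lambda_i+C.
\end{align}

The function $u=AW$ satisfies $u_i\le2W_i$, with equality in the $r_1$-neighborhood of $\gamma_i$. If $m_i\ge1$, some atom has weight at least $1/m_i$, and $e^{u_i}\ge\lambda_i^4/m_i$ on the corresponding ball $B_{r_1/\lambda_i}(x_l)$. Now $\varphi_i=-G*\nu_i+O(1)$, and the average of $G(\cdot,x')$ over $B_r(x)$ is at most $C-\frac1{2\pi}\log\max\{r,d(x,x')\}$. As $\nu_i$ has no atom on $\gamma_i$, we have $\nu_i(B_r(x))\to0$ as $r\to0$, uniformly for $x\in\gamma_i$. Hence for any $\varepsilon>0$ the average of $\varphi_i$ over $B_{r_1/\lambda_i}(x_l)$ is at least $-\varepsilon\log\lambda_i-C_\varepsilon$. By Jensen's inequality,
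\begin{align}\label{test2}
\log\int_Mh_ie^{u_i}\ge(2-\varepsilon)\log\lambda_i-C_\varepsilon.
\end{align}
This also holds when $m_i=0$, since then $u_i=0$ near $\gamma_i$. As $t_*\rho_i>4\pi m_i$, \eqref{test1} and \eqref{test2} give $I_t(W)\le L-c\sum_i\log\lambda_i$. This proves both upper bounds.

Let $y\in\p\mathcal C$, and choose $i$ with $s_i=1$. The trigonometric polynomial $P(z)=\prod_l|z-z_l|^2$ has degree at most $m_i$ and mean value at least $1$. So there is a real affine function $\ell$ on $\mathbb C^{m_i}$ whose value at the moment vector of a probability measure $\zeta$ is $\int Pd\zeta$. We have
$$\ell(0)\ge1,\qquad\ell(y_i)=0,\qquad\ell\big(\mathcal M_i(W^T(y))\big)=\int_M(P\circ\Pi)f_i.$$
At distance at least $r$ from all the $x_l$ we have $h_ie^{u_i}\le C_r$. By \eqref{test2}, the last integral therefore tends to $0$ as $T\to\infty$, uniformly in $y$. So for large $T$ the segment from $y$ to $\mathcal M(W^T(y))$ avoids $0$ for all $y\in\p\mathcal C$. The last assertion follows from the homotopy invariance of the Brouwer degree.
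\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-comp}, there are $t_0\in[t_*,1)$ and $R>0$ such that
\begin{align}\label{bound}
t\in[t_0,1],\quad\nabla I_t(w)=0,\quad I_t(w)\le L+3\quad\Longrightarrow\quad\|w\|<R.
\end{align}
Indeed, otherwise there would be an unbounded sequence of solutions, with energies bounded above and parameters $t_k\rho$, where $t_k\le1$ and $t_k\to1$. Since $\nabla\Phi$ is compact, \eqref{bound} gives $c_2>0$ such that
\begin{align}\label{shell}
t\in[t_0,1],\quad R\le\|w\|\le R+1,\quad I_t(w)\le L+3\quad\Longrightarrow\quad\|\nabla I_t(w)\|\ge2c_2.
\end{align}

Define $\tilde\Phi$ like $\Phi$, using the data $(\tilde\rho,\tilde h)$; the choice $(\tilde\rho,\tilde h)=(\rho,h)$ is allowed. For small $\delta_*$ it is well defined on $\{\|w\|\le R+2\}$ and has compact gradient there. By H\"older's inequality, $\tilde\Phi-\Phi$ is $O(\delta_*)$ in $C^1$ on this ball. Let $\vartheta(w)$ be a smooth function of $\|w\|^2$, equal to $1$ for $\|w\|\le R$ and to $0$ for $\|w\|\ge R+1$. Put
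$$\hat I_t=I_t-\vartheta\,(\tilde\Phi-\Phi).$$
We fix $\delta_*$ so small that $|\hat I_t-I_t|\le1$ and $\|\nabla\hat I_t-\nabla I_t\|\le c_2$ on $X$.

Let $t_1\in(t_0,1)$. By Lemmas \ref{lem-low} and \ref{lem-test}, we can choose $T$ so large that the last assertion of Lemma \ref{lem-test} holds and $I_{t_0}\circ W^T\le\inf_ZI_{t_1}-3$ on $\p\mathcal C$. Let $\Gamma$ be the class of continuous maps $\mathcal C\to X$ which equal $W^T$ on $\p\mathcal C$. For $s\in[1/t_1,1/t_0]$ put
$$e(s)=\inf_{\gamma\in\Gamma}\max_{\mathcal C}\hat I_{1/s}\circ\gamma.$$
Then $\inf_ZI_{t_1}-1\le e(s)\le L+1$, and $\hat I_{1/s}\circ W^T\le e(s)-1$ on $\p\mathcal C$.

We now use the monotonicity trick. The function $e$ is nondecreasing, so we may choose an interior point $s$ where it is differentiable. Put $t=1/s$. For $\varepsilon>0$ take $\gamma\in\Gamma$ with $\max\hat I_{1/(s+\varepsilon)}\circ\gamma\le e(s+\varepsilon)+\varepsilon$. Then $\max\hat I_t\circ\gamma\le e(s)+O(\varepsilon)$. At each point $w$ of $\gamma(\mathcal C)$ with $\hat I_t(w)\ge e(s)-\varepsilon$ we have, for small $\varepsilon$,
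$$\frac12\|w\|^2=\frac{\hat I_{1/(s+\varepsilon)}(w)-\hat I_t(w)}\varepsilon\le e'(s)+3.$$
Suppose that $\|\nabla\hat I_t\|$ were bounded away from zero near the level $e(s)$ in the ball $\{\frac12\|w\|^2\le e'(s)+4\}$. For small $\varepsilon$, the deformation lemma would then push $\gamma$ strictly below that level while fixing it on $\p\mathcal C$, which is impossible. So $\hat I_t$ has a bounded Palais-Smale sequence at the level $e(s)$.

Along this sequence $I_t\le L+3$ eventually. By \eqref{shell}, only finitely many terms lie in $\{R\le\|w\|\le R+1\}$. If infinitely many had norm greater than $R+1$, where $\hat I_t=I_t$, a subsequence would converge to a critical point of $I_t$ violating \eqref{bound}. So the sequence eventually lies in $\{\|w\|<R\}$, where $\nabla\hat I_t(w)=w/t-\nabla\tilde\Phi(w)$.

Since $t_1$ is arbitrary, we can take $t$ as close to $1$ as we wish. We thus obtain $w^k$ with $\|w^k\|<R$ and $w^k-\nabla\tilde\Phi(w^k)\to0$. By compactness a subsequence converges to some $w$ with $w=\nabla\tilde\Phi(w)$. Then
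$$u_i=(Aw)_i-\log\int_M\tilde h_ie^{(Aw)_i}$$
solves \eqref{toda} with data $(\tilde\rho,\tilde h)$.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor-cone} and \ref{cor-gb}]
In Corollary \ref{cor-cone} we have $\Delta\log h_i=\Delta\log h_i^*+4\pi\sum_p\alpha_{ip}(\delta_p-1)$, so \eqref{cond} holds.

For Corollary \ref{cor-gb}, denote the left side of \eqref{gb} by $\rho_i$. Integrating \eqref{geom} gives $\rho_i=\int_Me^{U_i}>0$, so \eqref{gb} is necessary. Conversely, assume \eqref{gb}. The measure $\nu_i+2K-\sum_ja_{ij}\rho_j$ has total mass zero, so it equals $\Delta\varphi_i$ for some $\varphi_i\in L^1(M)$. Then $h_i=e^{\varphi_i}$ satisfies \eqref{cond}. If $u$ is given by Theorem \ref{thm-main}, then $U_i=u_i+\varphi_i+\log\rho_i$ solves \eqref{geom}. On a torus \eqref{gb} always holds, since all entries of $A^{-1}$ are positive.
\end{proof}

\end{document}
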